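# Continuity of distributional solutions of local and nonlocal equations of porous medium type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the interior regularity of bounded distributional solutions of $\partial_tu-\mathcal L[\varphi(u)]=0$, where $\mathcal L$ is a symmetric Lévy operator and $\varphi$ is any nondecreasing locally Lipschitz function. We prove that $\varphi(u)$ is continuous whenever the heat kernel of $\mathcal L$ satisfies
$$\log\|p_t\|_\infty=o\big(\log\tfrac1t\,\log\log\tfrac1t\big)\qquad\text{as }t\to0 .$$
This covers all operators of positive order, however singular or anisotropic. The condition is sharp: with $O$ in place of $o$, the temperature in the one-phase Stefan problem can jump. The proof also gives continuity for Stefan problems with an arbitrary enthalpy graph and measurable, symmetric, time-independent coefficients, in every dimension. It replaces De Giorgi iteration by a count of oscillations in time.

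## 1. Introduction

The subject of this paper is the pointwise regularity of bounded distributional solutions of
$$\partial_tu-\mathcal L[\varphi(u)]=0\qquad\text{in }\Omega\times(0,T).\tag{1.1}$$
Here $\Omega\subset\mathbb R^N$ is open, $\varphi$ is nondecreasing, and
$$\mathcal L[\psi](x)=\operatorname{tr}\big(\sigma\sigma^TD^2\psi(x)\big)+\int_{|z|>0}\big(\psi(x+z)-\psi(x)-z\cdot D\psi(x)\mathbf 1_{|z|\le1}\big)\,d\mu(z)\tag{1.2}$$
generates a symmetric Lévy process. Examples are the Laplacian, the fractional Laplacians, sums of one-dimensional operators of different orders, and operators with purely atomic $\mu$. The nonlinearities include porous medium powers and Stefan problems with any number of phases.

Del Teso, Endal and Jakobsen [8, 9] proved that the Cauchy problem is well posed in $L^1\cap L^\infty$ for this whole class. Their theory leaves open which of the equations regularize. Since $\varphi$ may be constant on intervals, $u$ can jump. The quantity that may be continuous is the temperature $w=\varphi(u)$.

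Our main result is that $w$ is continuous for *every* locally Lipschitz $\varphi$, under one weak bound on the linear heat kernel. The modulus of continuity depends on $\varphi$ only through its Lipschitz constant. We also show that the heat kernel bound cannot be relaxed and that the Lipschitz assumption cannot be dropped.

The usual approach, De Giorgi iteration with intrinsic scaling, needs two kinds of structure. The operator must be comparable to one with a scaling law, and $\varphi$ must degenerate in a controlled way. Neither is available here, and we argue as follows.

Suppose that $w(x,\cdot)$ changes abruptly at time $0$, and let $X$ be the process generated by $\mathcal L$, started at $x$. A stochastic representation shows that the change is also seen at the point $X_s$ during $[-\Lambda s,0]$, where $\Lambda$ is large. It is seen at $X_{\Lambda s}$ *before* time $-\Lambda s$. A point that is typical for both $X_s$ and $X_{\Lambda s}$ therefore sees two changes. Repeating this produces arbitrarily many changes, which the energy estimate forbids. The heat kernel bound is used to find such points.

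Several ingredients are classical. They include time changes of Markov processes, integration of the equation in time as in the Baiocchi–Duvaut transform, and Oleinik's test function [17]. Control of a diffusion through its entropy goes back to Nash [15], and the selection of good scales by entropy growth is used for random walks in [4].

We now compare with earlier work, beginning with local equations. For the two-phase Stefan problem, continuity of the temperature is due to Caffarelli and Evans [5], DiBenedetto [10], Sacks [18] and Ziemer [19]. DiBenedetto and Vespri [11] treated arbitrary coercive enthalpy graphs, which correspond to Lipschitz $\varphi$. Their result covers the Laplacian in all dimensions, and measurable coefficients when $N=2$. Gianazza and Liao [12] obtained a modulus of continuity for finitely many phase transitions. To our knowledge, arbitrary graphs with measurable coefficients in dimension $N\ge3$ have not been treated. Theorem 2.6 settles this case for symmetric time-independent coefficients.

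For nonlocal equations, continuity was proved by Athanasopoulos and Caffarelli [2] for the fractional Laplacian with nonlinearities of Stefan or porous medium type; see also [7]. Measurable kernels are considered in [6], in [13] for the two-phase Stefan problem, and in [14] for powers. In these papers the kernel is comparable near the origin to that of a fractional operator, and $\varphi$ has a special form.

Our results do not contain all of these. Our modulus is not explicit, and we do not cover fast diffusion or time-dependent coefficients.

**Outline.** Section 2 contains the assumptions and results. Continuity is proved in Section 3, using a criterion verified in Section 4 and estimates proved in Section 6. The counterexamples are in Section 5. The appendix contains a consistency lemma.

**Notation.** $B_r$ is the open ball of radius $r$ about the origin. The symbol of $-\mathcal L$ is
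$$\Psi(\xi)=|\sigma^T\xi|^2+\int(1-\cos z\cdot\xi)\,d\mu(z).$$
The heat kernel $p_t$ is the probability measure with Fourier transform $e^{-t\Psi}$, identified with its density when it has one. We set $\|p_t\|_\infty=\infty$ if there is no bounded density, and $P_tf=p_t*f$.

## 2. The main results

We use the following assumptions.

- $(\mathrm A_\varphi)$ $\varphi:\mathbb R\to\mathbb R$ is nondecreasing and locally Lipschitz, with $\varphi(0)=0$.
- $(\mathrm A_{\mathcal L})$ $\sigma$ is a constant matrix, and $\mu\ge0$ is a symmetric measure with $\int\min\{|z|^2,1\}\,d\mu<\infty$.
- $(\mathrm A_p)$ $\displaystyle\liminf_{t\to0^+}\frac{\log\|p_t\|_\infty}{\log\frac1t\,\log\log\frac1t}=0$.

**Definition 2.1.** A function $u\in L^\infty(\mathbb R^N\times(0,T))$ is a distributional solution of (1.1) if
$$\iint\big(u\,\partial_t\psi+\varphi(u)\mathcal L[\psi]\big)\,dx\,dt=0\qquad\text{for all }\psi\in C_c^\infty(\Omega\times(0,T)).$$

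No integrability, finite energy, or initial condition is required.

**Theorem 2.2 (Continuity).** *Assume $(\mathrm A_\varphi)$, $(\mathrm A_{\mathcal L})$ and $(\mathrm A_p)$. Let $u$ be a distributional solution of (1.1) with $|u|\le M$. Then $\varphi(u)$ agrees a.e. with a continuous function in $\Omega\times(0,T)$.*

*On the set $\{\operatorname{dist}(x,\Omega^c)>d,\ d<t<T\}$, it has a modulus of continuity depending only on $\mathcal L$, $d$, $M$ and the Lipschitz constant of $\varphi$ on $[-M,M]$.*

If $\varphi$ is strictly increasing, then $u$ itself is continuous. The next two results show that the assumptions are needed.

**Theorem 2.3 (Sharpness in $\mathcal L$).** *For every $N\ge1$ there is an operator satisfying $(\mathrm A_{\mathcal L})$, with $\sigma=0$, such that:*

*(a) $p_t\in C^\infty$ for $t>0$, and $\log\|p_t\|_\infty=O(\log\frac1t\,\log\log\frac1t)$ as $t\to0$;*

*(b) the Stefan problem $\partial_tu=\mathcal L[u^+]$ in $\mathbb R^N\times(0,\infty)$ has a bounded distributional solution, with data in $L^1\cap L^\infty$, for which $u^+$ has no continuous representative.*

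**Proposition 2.4 (Failure for Hölder $\varphi$).** *Let $N\ge3$ and $0<m<(N-2)/N$. There is a strictly increasing $\varphi\in C^{0,m}_{\rm loc}(\mathbb R)$ for which $\partial_tu=\Delta\varphi(u)$ has a bounded distributional solution, with smooth integrable data, such that $\varphi(u)$ has no continuous representative.*

### 2.1. Application 1: Operators of positive order

**Corollary 2.5.** *Theorem 2.2 applies if*
$$\frac{\log\Psi(\xi)\,\log\log|\xi|}{\log|\xi|}\to\infty\qquad\text{as }|\xi|\to\infty .$$
*In particular, it applies if $\Psi(\xi)\ge c|\xi|^\alpha$ for some $c,\alpha>0$ and all large $|\xi|$.*

No matching upper bound on $\Psi$ is needed. The corollary includes every nondegenerate symmetric stable operator, whatever its spectral measure, and $-\sum_i(-\partial_{x_i}^2)^{s_i}$ with $0<s_i\le1$. Its hypothesis is preserved if any other operator (1.2) is added.

For these operators and locally Lipschitz $\varphi$, the solutions constructed in [8, 9] therefore have continuous temperature for $t>0$.

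### 2.2. Application 2: Measurable coefficients

**Theorem 2.6.** *Assume $(\mathrm A_\varphi)$. Let $\mathsf a(x)$ be a measurable symmetric matrix with $\nu I\le\mathsf a\le\nu^{-1}I$, where $\nu>0$. Let $|u|\le M$ and $\varphi(u)\in L^2_{\rm loc}(0,T;H^1_{\rm loc}(\Omega))$, and suppose that*
$$\partial_tu=\operatorname{div}\big(\mathsf a(x)D\varphi(u)\big)\qquad\text{in }\mathcal D'(\Omega\times(0,T)).$$
*Then the conclusions of Theorem 2.2 hold, with the dependence on $\mathcal L$ replaced by dependence on $N$ and $\nu$.*

### 2.3. Remarks and extensions

The proof uses $(\mathrm A_p)$ only through the following condition of Wiener type.

- $(\mathrm A_\rho)$ $p_t\in L^1$ for all $t>0$. For every sufficiently large $\Lambda$ there is a Borel function $\rho_\Lambda:(0,1)\to[0,1]$ with $\int_0^1\rho_\Lambda(s)^2\,\frac{ds}s=\infty$ such that, for all Borel sets $A$,
$$p_s(A)\ge\tfrac{15}{16}\quad\Longrightarrow\quad p_{\Lambda s}(A)\ge\rho_\Lambda(s).$$

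**Theorem 2.7.** *Assumption $(\mathrm A_p)$ implies $(\mathrm A_\rho)$, and Theorem 2.2 remains true with $(\mathrm A_\rho)$ in place of $(\mathrm A_p)$.*

Thus $(\mathrm A_p)$ is sharp as a growth condition, but it is not necessary. Example 4.3 verifies $(\mathrm A_\rho)$ for the zero-order operator $-\log(I-\Delta)$, whose heat kernel is unbounded for small times.

## 3. The proof of continuity

### 3.1. Preliminary results

We treat Theorems 2.2, 2.6 and 2.7 together. By a *kernel* we mean a symmetric Markov transition density $p_t(x,y)$ on $\mathbb R^N$, of total mass one, whose semigroup $P_t$ is strongly continuous on $L^2$. We write
$$p_t(x,A)=\int_Ap_t(x,y)\,dy,\qquad\mathcal L_\varepsilon=\frac{P_\varepsilon-I}{\varepsilon}.$$

Fix a family of kernels for which the following hold, uniformly in the kernel and in $x$.

- **(K1)** $\int\min\{|x-y|^2,1\}\,p_t(x,y)\,dy\le C_1t$.
- **(K2)** For each $t>0$, $\|p_t(x,\cdot)-p_t(x',\cdot)\|_{L^1}\to0$ as $|x-x'|\to0$, and $p_t\big(x,\{p_t(x,\cdot)>R\}\big)\to0$ as $R\to\infty$.
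- **(K3)** The second sentence of $(\mathrm A_\rho)$ holds with $p_s(x,A)$ and $p_{\Lambda s}(x,A)$ in place of $p_s(A)$ and $p_{\Lambda s}(A)$.

Let $\mathcal S$ be the class of triples $(p,\varphi,u)$ with the following properties. The kernel $p$ belongs to the family. The function $\varphi$ is nondecreasing and $1$-Lipschitz, with $\varphi(0)=0$. The function $u$ is Borel on $\mathbb R^N\times(-2,0]$, with $|u|\le M$. Finally, for some $t_1\in(-2,-\frac32)$, the functions $w=\varphi(u)$ and $W(t)=\int_{t_1}^tw\,dt'$ satisfy
$$\mathcal L_\varepsilon W\to u-u(\cdot,t_1)\quad\text{in }L^2(B_4\times(t_1,0))\quad\text{as }\varepsilon\to0.\tag{3.1}$$

**Lemma 3.1.** *A solution in the sense of Definition 2.1 or Theorem 2.6, on an open set containing $\overline{B_5}\times[-2,0]$, satisfies (3.1). In the second case $u$ is extended by zero in $x$.*

The proof is in Appendix A.

When $w(x,\cdot)$ is continuous on a closed interval $I$, we measure the mean size of its $n$ largest successive changes by
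$$v_n(x;I)=\frac1n\max\Big\{\sum_{i=1}^n|w(x,b_i)-w(x,a_i)|:\ a_1\le b_1\le\dots\le a_n\le b_n\text{ in }I\Big\}.$$
Thus $v_1$ is the oscillation on $I$. For adjacent intervals $I$ and $J$,
$$0\le v_{2n}\le v_n\le2M,\qquad v_n(x;I)+v_n(x;J)\le2v_{2n}(x;I\cup J).\tag{3.2}$$
For $0<h\le1$, put $D_h=B_{1+h^{1/4}}\subset B_2$.

**Proposition 3.2.** *There is $C_0=C_0(N,M,C_1)$ such that every element of $\mathcal S$ has the following properties.*

*(a) $\|\partial_tw\|_{L^2(B_2\times(-1,0))}\le C_0$. In particular, $w(x,\cdot)$ has a continuous representative on $[-1,0]$ for a.e. $x\in B_2$.*

*(b) If $0<s\le r\le h/16$ and $h\le1$, then for a.e. $x\in D_s$,*
$$v_n(x;[-s,0])\le\int_{D_h}v_n(y;[-h,-r])\,p_r(x,y)\,dy+C_0\frac rh.\tag{3.3}$$

*(c) If $0<s\le h/16$ and $h\le1$, then for a.e. $x\in B_1$,*
$$\Big|w(x,0)-\int_{D_h}w(y,0)p_s(x,y)\,dy\Big|\le\int_{D_h}v_1(y;[-h,0])\,p_s(x,y)\,dy+C_0\frac sh.$$

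This is proved in Section 6. Two features of (3.3) are essential: the error does not depend on $n$, and the interval on the right ends at $-r$.

### 3.2. The proof of Theorems 2.2, 2.6 and 2.7

Define
$$\omega_n(h)=\sup_{\mathcal S}\|v_n(\cdot;[-h,0])\|_{L^\infty(D_h)},\qquad\omega_n=\lim_{h\to0^+}\omega_n(h).$$
Each $\omega_n(\cdot)$ is nondecreasing and bounded by $2M$. We will show that $\omega_1=0$.

**Lemma 3.3.** *$\omega_n\to0$ as $n\to\infty$.*

*Proof.* Let $V(y)=\int_{-1}^0|\partial_tw(y,t)|\,dt$. Then $\|V\|_{L^2(B_2)}\le C_0$ and $v_n(y;[-1,0])\le\min\{2M,V(y)/n\}$. Apply (3.3) with $r=s$ and $h=1$, and split the integral according to whether $p_s(x,y)\le R$. This gives
$$\omega_n\le\frac{C_0\sqrt R}{n}+2M\sup_{p,x}p_s\big(x,\{p_s(x,\cdot)>R\}\big)+C_0s .$$
Let $n\to\infty$, then $R\to\infty$ using (K2), and finally $s\to0$. ∎

**Lemma 3.4.** *$\omega_{2n}=\omega_n$ for every $n$.*

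*Proof.* By (3.2), $\omega_{2n}\le\omega_n$. Suppose that $\delta:=(\omega_n-\omega_{2n})/2>0$. Choose $h_0\in(0,1]$ and a large $\Lambda\ge16$ such that
$$\omega_{2n}(h_0)\le\omega_{2n}+\delta,\qquad\omega_n(h_0)\le\omega_n+\frac\delta{64},\qquad\frac{C_0}\Lambda\le\frac\delta{64}.$$

*Step 1.* We claim that, for $16\Lambda s\le h\le h_0$,
$$\omega_n(s)\le\omega_n(h)-\delta\rho_\Lambda(s)+C_0\Lambda\frac sh.\tag{3.4}$$
Since $\omega_n(s)\ge\omega_n$, it suffices to consider elements of $\mathcal S$ and points $x\in D_s$ with
$$v_n(x;[-s,0])>\omega_n-\delta/64 .$$
We may discard a null set of such points. Put
$$f=\mathbf 1_{D_{\Lambda s}}\,v_n(\cdot;[-\Lambda s,0]),\qquad A=\{y\in D_{\Lambda s}:f(y)\ge\omega_n-\delta\}.$$
By (3.3) with $(r,h)$ replaced by $(s,\Lambda s)$, we have $P_sf(x)\ge\omega_n-\delta/32$. On the other hand, $f\le\omega_n+\delta/64$ a.e., and $f\le\omega_n-\delta$ outside $A$. Hence $p_s(x,A^c)\le3/64<1/16$, and (K3) gives
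$$p_{\Lambda s}(x,A)\ge\rho_\Lambda(s).$$

Points of $A$ cannot also have large changes at earlier times. Indeed, by (3.2), for a.e. $y\in A$,
$$v_n(y;[-h,-\Lambda s])\le2\omega_{2n}(h)-f(y)\le2(\omega_{2n}+\delta)-(\omega_n-\delta)=\omega_n-\delta .$$
Therefore $v_n(\cdot;[-h,-\Lambda s])\le\omega_n(h)-\delta\mathbf 1_A$ a.e. in $D_h$. Inserting this in (3.3) with $r=\Lambda s$ proves (3.4).

*Step 2.* For $0<\lambda<1$, set $k=C_2/\lambda$, where $C_2=\max\{16\Lambda,\,2C_0\Lambda/\delta\}$. If $\rho_\Lambda(s)>\lambda$ and $ks\le h_0$, then (3.4) gives
$$\omega_n(ks)-\omega_n(s)\ge\delta\lambda/2 .$$
Since $\omega_n(\cdot)$ is nondecreasing with values in $[0,2M]$,
$$\int_0^{h_0/k}\big(\omega_n(ks)-\omega_n(s)\big)\frac{ds}s\le2M\log k .$$
Consequently,
$$\int_0^1\mathbf 1_{\{\rho_\Lambda(s)>\lambda\}}\frac{ds}s\le\frac{4M}{\delta\lambda}\log\frac{C_2}\lambda+\log\frac{C_2}{\lambda h_0}.$$
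Multiply by $2\lambda$ and integrate over $0<\lambda<1$. We obtain $\int_0^1\rho_\Lambda^2\,ds/s<\infty$, which contradicts (K3). ∎

*Proof of Theorems 2.2, 2.6 and 2.7.* The two lemmas give $\omega_1=\lim_j\omega_{2^j}=0$. By Proposition 3.2(c), for $x,x'\in B_1$ outside a null set, $t,t'\in[-h,0]$, and $s\le h/16$,
$$|w(x,t)-w(x',t')|\le4\omega_1(h)+2C_0\frac sh+M\|p_s(x,\cdot)-p_s(x',\cdot)\|_{L^1}.\tag{3.5}$$
Choose $h$ small, then $s$, and then $|x-x'|$. By (K2), the right-hand side is then small uniformly over $\mathcal S$.

We next verify (K1)–(K3). For a Lévy operator, (K1) follows from
$$P_tf-f=\int_0^tP_r\mathcal L[f]\,dr,\qquad f(z)=1-e^{-|z|^2}.$$
Property (K2) holds because $p_t\in L^1$, and (K3) is $(\mathrm A_\rho)$. Proposition 4.1 below shows that $(\mathrm A_p)$ implies $(\mathrm A_\rho)$.

For Theorem 2.6, take all kernels of operators $\operatorname{div}(\mathsf aD\,\cdot)$ with a given ellipticity constant. They are Hölder continuous in $x$, uniformly for each $t>0$ [15], and they satisfy Aronson's bounds [1]:
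$$c\,t^{-N/2}e^{-C|x-y|^2/t}\le p_t(x,y)\le C\,t^{-N/2}e^{-c|x-y|^2/t}.$$
These give (K1) and (K2). For $\Lambda\ge C/c$ they also give $p_{\Lambda s}\ge c_\Lambda p_s$, so (K3) holds with a constant $\rho_\Lambda>0$.

Finally, let $\ell>0$ be a Lipschitz constant of $\varphi$ on $[-M,M]$. Redefine $\varphi$ to be constant on each side of this interval. If $\operatorname{dist}(x_0,\Omega^c)>d$ and $d<b<T$, consider
$$\ell\,u(x_0+dx/6,\ b+dt/3).$$
This function solves an equation of the same type with the $1$-Lipschitz nonlinearity $\varphi(\cdot/\ell)$. The change of variables preserves (K1)–(K3), with constants depending on $d$ and $\ell$. By Lemma 3.1 the new solution belongs to $\mathcal S$, with $\ell M$ in place of $M$.

Apply (3.5) for a countable dense set of $(x_0,b)$ and rational $h,s$. This yields a continuous representative with the stated modulus. ∎

## 4. Heat kernel criteria

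**Proposition 4.1.** *Under $(\mathrm A_{\mathcal L})$, assumption $(\mathrm A_p)$ implies $(\mathrm A_\rho)$.*

*Proof.* By $(\mathrm A_p)$ and the semigroup property, $p_t\in L^1\cap L^\infty$ for all $t>0$. Let $\mathcal E(f)=\int\Psi|\hat f|^2\,d\xi$, with the unitary Fourier transform, and put
$$f_s=\sqrt{1+p_s}-1,\qquad\kappa(s)=s\,\mathcal E(f_s).$$

*Step 1: An entropy bound.* Let $H(a)=(1+a)\log(1+a)-a$, so that $0\le H(a)\le a\log(1+a)$ for $a\ge0$. The inequality $(a-b)(\log a-\log b)\ge4(\sqrt a-\sqrt b)^2$ gives
$$-\big(\mathcal L_\varepsilon p_s,\log(1+p_s)\big)_{L^2}\ge-4(\mathcal L_\varepsilon f_s,f_s)_{L^2}.$$
Letting $\varepsilon\to0$, we find that $-\frac d{ds}\int H(p_s)\,dx\ge4\mathcal E(f_s)$. Hence
$$\int_t^1\kappa(s)\frac{ds}s\le\frac14\log(1+\|p_t\|_\infty).\tag{4.1}$$

*Step 2: Returning to a set.* Since $p_s$ concentrates at the origin,
$$\|\sqrt{p_s}-f_s\|_{L^2}^2\le\int\min\{1,p_s\}\,dx\to0\qquad\text{as }s\to0 .$$
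Choose $s_0<1$ such that $\|\sqrt{p_s}-f_s\|_{L^2}\le1/12$ for $s\le s_0$. Fix such an $s$ with $\kappa(s)<\infty$.

Let $p_s(A)\ge15/16$ and $g=\mathbf 1_A\sqrt{p_s}$. Let $\Pi$ be the Fourier projection onto $\{\Psi\le36\,\mathcal E(f_s)\}$. Then $\|(I-\Pi)f_s\|_{L^2}\le1/6$, so
$$\|(I-\Pi)g\|_{L^2}\le\tfrac14+\tfrac1{12}+\tfrac16=\tfrac12,\qquad\|\Pi g\|_{L^2}^2\ge\tfrac{15}{16}-\tfrac14>\tfrac12 .$$
Jensen's inequality gives $P_{(\Lambda-1)s}\,g\le\sqrt{p_{\Lambda s}}$. It follows that
$$\tfrac12e^{-36\Lambda\kappa(s)}\le\big(g,P_{(\Lambda-1)s}\,g\big)_{L^2}\le\int_A\sqrt{p_s\,p_{\Lambda s}}\,dx\le\sqrt{p_{\Lambda s}(A)}.$$
We may therefore take $\rho_\Lambda(s)=\frac14e^{-72\Lambda\kappa(s)}\mathbf 1_{s\le s_0}$.

*Step 3: Divergence.* Put $J=\log(s_0/t)$. By Jensen's inequality and (4.1),
$$\int_t^{s_0}\rho_\Lambda(s)^2\frac{ds}s\ge\frac J{16}\exp\Big(-\frac{36\Lambda\log(1+\|p_t\|_\infty)}J\Big).$$
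Along the sequence provided by $(\mathrm A_p)$, the right-hand side is $J^{1-o(1)}$, which tends to infinity. ∎

Corollary 2.5 follows from the next lemma.

**Lemma 4.2.** *Let $\gamma>0$, and suppose that $\log\Psi(\xi)\ge\gamma\log|\xi|/\log\log|\xi|$ for large $|\xi|$. Then $p_t\in C^\infty$ for $t>0$, and*
$$\limsup_{t\to0^+}\frac{\log\|p_t\|_\infty}{\log\frac1t\,\log\log\frac1t}\le\frac{4N}\gamma .$$

*Proof.* Smoothness holds because $\Psi(\xi)/\log|\xi|\to\infty$. Let $J=\log\frac1t$ and $R=\exp(4\gamma^{-1}J\log J)$. For small $t$ and $|\xi|\ge R$, we have $\Psi(\xi)\ge t^{-2}$, and hence
$$t\Psi(\xi)\ge\Psi(\xi)^{1/2}\ge(N+1)\log|\xi| .$$
Thus $\|p_t\|_\infty\le\int e^{-t\Psi}\,d\xi\le C(R^N+1)$. ∎

**Example 4.3.** For $\mathcal L=-\log(I-\Delta)$, the kernel $p_s$ is a mixture of the Gaussian kernels of $e^{v\Delta}$ with weight $\gamma_s(v)=v^{s-1}e^{-v}/\Gamma(s)$.

For small $s$, the set $\{v^s<1/4\}$ has $\gamma_s$-measure at most $1/2$. On its complement, $\gamma_{\Lambda s}\ge4^{1-\Lambda}\gamma_s$. Hence
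$$p_{\Lambda s}(A)\ge4^{1-\Lambda}\big(p_s(A)-\tfrac12\big),$$
and $(\mathrm A_\rho)$ holds.

## 5. Counterexamples

### 5.1. A jump of the temperature

We construct a Lévy process whose position reveals how long it has been running. This allows a melting front to reach a point while carrying a fixed positive temperature.

Let $q=2^{11}$ and $K_j=\lceil160\log(j+1)\rceil$ for $j\ge1$. Divide the positive integers into consecutive blocks $I_j$ of length $K_j$. Define
$$z_k=\tfrac12q^{-k},\qquad n_k=2^j\ \text{ for }k\in I_j,\qquad\mu_1=\sum_k\frac{n_k}2(\delta_{z_k}+\delta_{-z_k}).$$
Since $n_k\le2^k$, this is a Lévy measure on $\mathbb R$. Let $\mathcal L=\mathcal L^\mu$ be the sum of the corresponding operators in the $N$ coordinate directions. Let $X$ be its process, started at $0$.

**Lemma 5.1.** *There is a bounded continuous function $\Theta\ge0$, with $\Theta(0)=0$, such that*
$$C_*:=\sup_x\int\big(\Theta(x+z)-\Theta(x)\big)^+d\mu(z)<\infty\tag{5.1}$$
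*and*
$$\lim_{t\to0^+}\mathbb P\big(\Theta(X_r)\ge r\text{ for all }r\le t\big)=1.\tag{5.2}$$

*Proof.* The function will depend only on the first coordinate, so we may take $N=1$. Put $h(a)=e^{-1/a}$, with $h(0)=0$, and define
$$a_j(x)=\frac2{K_j}\sum_{l\in I_j}\operatorname{dist}(q^lx,\mathbb Z)\in[0,1],\qquad\theta_j=2^{-j}h(a_j),\qquad\theta=\sup_j\theta_j .$$
Then $\theta$ is bounded and continuous, and $\theta(0)=0$. Write $k_j=\max I_j$. We will use that $n_k\le2^{j+k-k_j}$ for $k>k_j$.

*Step 1: Proof of (5.1) for $\theta$.* Since $q^lz_k\in\mathbb Z$ for $l>k$, a jump $\pm z_k$ changes $a_j$ by at most $d_{jk}/K_j$, where
$$d_{jk}=\sum_{l\in I_j,\ l\le k}q^{l-k}\le2 .$$
For $k>k_j$ we have $d_{jk}\le2q^{k_j-k}$. Hence $\sum_kn_kd_{jk}\le3K_j2^j$. Using $h'(a)\le Ce^{-1/(2a)}$, we obtain
$$\int|\theta_j(x+z)-\theta_j(x)|\,d\mu_1(z)\le3\sup_{a\le a_j(x)+2/K_j}h'(a)\le C\Big(\big(2^j\theta(x)\big)^{1/4}+e^{-K_j/8}\Big).$$
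Only indices with $2^{-j}>\theta(x)$ can contribute to $(\theta(x+z)-\theta(x))^+$. The sum of the right-hand sides over these indices is bounded independently of $x$.

*Step 2: A lower bound for $\theta(X_r)$.* Fix $j$. Let $\nu_k$ count the jumps $\pm z_k$ up to time $2^{1-j}$. These are independent Poisson variables with means $2^{1-j}n_k$.

Call $l\in I_j$ *good* if there is exactly one jump $\pm z_l$ in $[0,2^{-j}]$ and none in $(2^{-j},2^{1-j}]$. These events are independent and have probability $e^{-2}$. For good $l$ and $r\in[2^{-j},2^{1-j}]$,
$$2\operatorname{dist}(q^lX_r,\mathbb Z)\ge1-\sum_{k>l}\nu_kq^{l-k}.$$
Thus $K_ja_j(X_r)\ge G_j-R_j$ on this time interval, where $G_j$ is the number of good indices and
$$R_j=\sum_k\nu_ke_{jk},\qquad e_{jk}=\sum_{l\in I_j,\ l<k}q^{l-k}\le\frac1{q-1}.$$
For $k>k_j$ we have $e_{jk}\le q^{k_j-k+1}/(q-1)$, and so $\mathbb ER_j\le8K_j/(q-1)$. Since $e^a-1\le2a$ on $[0,1]$,
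$$\mathbb Ee^{R_j}\le e^{16K_j/(q-1)}\le e^{K_j/80}.$$
Moreover,
$$\mathbb Ee^{-G_j}=\big(1-e^{-2}(1-e^{-1})\big)^{K_j}\le e^{-0.085K_j}.$$
Markov's inequality now gives
$$\mathbb P(R_j\ge K_j/40)+\mathbb P(G_j\le K_j/20)\le2e^{-K_j/80}\le2(j+1)^{-2}.$$
Outside these two events, $\theta(X_r)\ge2^{-j}e^{-40}\ge\frac12e^{-40}r$ on $[2^{-j},2^{1-j}]$. The probabilities are summable, so $\Theta=2e^{40}\theta$ satisfies (5.1) and (5.2). ∎

*Proof of Theorem 2.3.* (a) For large $|\xi|$, let $\xi_i$ be its largest coordinate in absolute value. Choose $k$ with $|\xi_i|z_k\in[q^{-1},1)$. Then $\Psi(\xi)\ge cn_k$ and $k\ge c\log|\xi|$.

If $k\in I_j$, then $k\le Cj\log(j+1)$, so $\log n_k\ge ck/\log k$. Hence Lemma 4.2 applies with some $\gamma>0$.

(b) We prescribe the melting time and compute the latent heat from it, as with the barriers in the Skorokhod embedding problem [16]. By (5.2), there is $t_0>0$ such that the event
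$$G=\{\Theta(X_r)\ge r\text{ for all }r\le t_0,\ \ |X_{t_0}|<1\}$$
has probability at least $1/2$. Set
$$m=(t_0-\Theta)^+,\qquad\chi(x,t)=\mathbf 1_{t<m(x)},\qquad g=\mathbf 1_{B_1}.$$
For $\lambda>0$, the solution of $\partial_tw_\lambda=\mathcal L[w_\lambda]-\lambda\chi w_\lambda$ with data $g$ is
$$w_\lambda(x,t)=\mathbb E\Big[g(x+X_t)\exp\Big(-\lambda\int_0^t\chi(x+X_r,t-r)\,dr\Big)\Big]\in[0,1].\tag{5.3}$$

*Step 1: The absorbed heat is bounded.* Put $W_\lambda(x,t)=\int_0^tw_\lambda\,dt'$. We claim that
$$\lambda W_\lambda(x,m(x))\le1+C_*\qquad\text{for a.e. }x.\tag{5.4}$$
First replace $\mu$ by the finite measure $\mu'=\mathbf 1_{|z|>\eta}\,\mu$, so that the integrated equation holds pointwise. Let $S=\sup_xW_\lambda(x,m(x))$. Since $w_\lambda\le1$, we have $W_\lambda(y,t)\le S+(t-m(y))^+$ for all $y$ and $t$. Integrating the equation up to time $m(x)$ gives
$$\begin{aligned}\lambda W_\lambda(x,m(x))&\le1+\mathcal L^{\mu'}[W_\lambda(\cdot,m(x))](x)\\&\le1+\mu'(\mathbb R^N)\big(S-W_\lambda(x,m(x))\big)+\int\big(m(x)-m(x+z)\big)^+d\mu(z).\end{aligned}$$
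The last integral is at most $C_*$. Along a maximizing sequence we obtain $\lambda S\le1+C_*$.

As $\eta\to0$, the semigroups converge strongly in $L^2$. By Duhamel's formula and Gronwall's inequality, so do the solutions. This proves (5.4).

*Step 2: The solution.* Define
$$u_\lambda(x,t)=w_\lambda(x,t)-\lambda\int_{\min\{t,m(x)\}}^{m(x)}w_\lambda(x,t')\,dt'.$$
Then $\partial_tu_\lambda=\mathcal L[w_\lambda]$. By (5.4), the functions $u_\lambda$ and their initial values are uniformly bounded. They are also bounded in $L^1(\mathbb R^N)$, since $\lambda\iint\chi w_\lambda\le\|g\|_{L^1}$.

As $\lambda\to\infty$, $w_\lambda$ decreases pointwise to a function $w\ge0$. By (5.4), $w=0$ a.e. in $\{t<m(x)\}$. Take weak-$*$ limits of $u_\lambda$ and of its initial values along a subsequence. The limit $u$ satisfies $u=w$ in $\{t>m(x)\}$ and $u\le0$ in $\{t<m(x)\}$. Thus $w=u^+$, and $u$ solves the Stefan problem with data in $L^1\cap L^\infty$.

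*Step 3: The jump.* On $G$ we have $m(X_r)\le t_0-r$ for all $r\le t_0$. By (5.3) and the Markov property,
$$\mathbb E\,w(X_s,t_0-s)\ge\mathbb P(G)\ge\tfrac12\qquad\text{for }0<s<t_0.\tag{5.5}$$
The point $(0,t_0)$ lies on the boundary of the open set $\{t<m(x)\}$. A continuous representative of $w$ would therefore vanish there. Since $X_s$ has a density, the average of the left-hand side of (5.5) over $s\in(0,\eta)$ would then tend to zero with $\eta$. This contradicts (5.5). ∎

### 5.2. A nonlinearity that is not Lipschitz

*Proof of Proposition 2.4.* The example combines extinction, as in very fast diffusion, with degeneracy at the maximum. Let $\gamma=(N-2)/m>N$ and $U(r)=(1+r^2)^{-\gamma/2}$. Define $F$ by
$$F'(r)=\tfrac12r^{1-N}\int_0^r\varrho^NU'(\varrho)\,d\varrho,\qquad F(\infty)=0 .$$
Then $F$ is strictly decreasing, $F'(r)\sim-cr^{1-N}$ at infinity, and $\Delta F=\frac r2U'$ for the associated radial function.

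Define $\varphi$ on $[0,1]$ by $\varphi(U(r))=F(r)$ and $\varphi(0)=0$, and extend it with slope one. On $(0,1)$, the derivative $\varphi'=F'/U'$ is positive and continuous. It tends to zero at $1$ and is asymptotic to a multiple of $a^{m-1}$ as $a\to0$. Thus $\varphi$ is strictly increasing and belongs to $C^{0,m}_{\rm loc}$.

For $t<1$, the function $u(x,t)=U(|x|/\sqrt{1-t})$ is a classical solution. It tends to zero in $L^1$ as $t\to1$, so its extension by zero is a distributional solution for all $t>0$. But $\varphi(u)$ is continuous for $t<1$, equals $F(0)>0$ at $x=0$ for all $t<1$, and vanishes for $t>1$. ∎

## 6. Auxiliary approximate equation

It remains to prove Proposition 3.2. Fix an element of $\mathcal S$. In this section $C$ depends only on $N$, $M$ and $C_1$.

Choose a smooth $\varphi_\varepsilon$ with
$$0<\varphi_\varepsilon'\le1,\qquad\varphi_\varepsilon(0)=0,\qquad|\varphi_\varepsilon-\varphi|\le\varepsilon^2\ \text{ on }[-M,M].$$
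We seek $u_\varepsilon$, equal to $u$ outside $B_4$, such that $w_\varepsilon=\varphi_\varepsilon(u_\varepsilon)$ satisfies
$$u_\varepsilon(x,t)=u(x,t_1)+\int_{t_1}^t\mathcal L_\varepsilon w_\varepsilon(x,t')\,dt',\qquad x\in B_4,\quad t_1\le t\le0.\tag{6.1}$$
Equivalently, in $B_4$,
$$u_\varepsilon(t)=e^{-(t-t_1)/\varepsilon}u(t_1)+\frac1\varepsilon\int_{t_1}^te^{-(t-t')/\varepsilon}\big(u_\varepsilon-w_\varepsilon+P_\varepsilon w_\varepsilon\big)\,dt'.$$
The map $f\mapsto f-\varphi_\varepsilon(f)+P_\varepsilon\varphi_\varepsilon(f)$ is Lipschitz in the supremum norm, preserves order, and fixes constants. Picard iteration therefore gives a Borel solution with $|u_\varepsilon|\le M$. It is Lipschitz in $t$ for every $x\in B_4$.

### 6.1. Energy estimate and convergence

**Lemma 6.1.** *$\|\partial_tw_\varepsilon\|_{L^2(B_2\times(-1,0))}\le C$.*

*Proof.* Put
$$J(x,y)=\frac{p_\varepsilon(x,y)}\varepsilon,\qquad\Gamma(x)=\int\big(w_\varepsilon(y)-w_\varepsilon(x)\big)^2J(x,y)\,dy .$$
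For each of the two fixed cutoffs $\zeta$ below, (K1) gives $\int(\zeta(y)-\zeta(x))^2J(x,y)\,dy\le C$.

Let $\Phi_\varepsilon(a)=\int_0^a\varphi_\varepsilon$. By (6.1),
$$\Gamma=\mathcal L_\varepsilon(w_\varepsilon^2)-2\partial_t\Phi_\varepsilon(u_\varepsilon)\qquad\text{in }B_4 .$$
Take $\zeta\in C_c^\infty(B_4)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_3$. By symmetry of $J$ and the Cauchy–Schwarz inequality,
$$\int\zeta^2\mathcal L_\varepsilon(w_\varepsilon^2)\,dx\le2M\iint\zeta(x)\,|\zeta(x)-\zeta(y)|\,|w_\varepsilon(x)-w_\varepsilon(y)|\,J\,dy\,dx\le C\int\zeta\sqrt\Gamma\,dx .$$
Young's inequality and integration in time give
$$\int_{t_1}^0\int_{B_3}\Gamma\,dx\,dt\le C.\tag{6.2}$$

Next take $\zeta\in C_c^\infty(B_3)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_2$. Let
$$e(t)=\frac12\iint\zeta(x)\zeta(y)\big(w_\varepsilon(x)-w_\varepsilon(y)\big)^2J\,dy\,dx\le\int_{B_3}\Gamma\,dx .$$
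Differentiating and writing $\zeta(y)=\zeta(x)+(\zeta(y)-\zeta(x))$, we obtain
$$e'\le-2\int\zeta^2\,\partial_tw_\varepsilon\,\partial_tu_\varepsilon\,dx+C\int\zeta\,|\partial_tw_\varepsilon|\sqrt\Gamma\,dx .$$
Since $\partial_tw_\varepsilon\,\partial_tu_\varepsilon\ge|\partial_tw_\varepsilon|^2$, it follows that
$$e'+\int\zeta^2|\partial_tw_\varepsilon|^2\,dx\le C\int_{B_3}\Gamma\,dx .$$
Multiply by $t-t_1$, integrate, and use (6.2). ∎

**Lemma 6.2.** *Proposition 3.2(a) holds, and $\sup_{-1\le t\le0}|w_\varepsilon-w|\to0$ in $L^2(B_2)$.*

*Proof.* Let $E(t)=\mathbf 1_{B_4}\int_{t_1}^t(w_\varepsilon-w)\,dt'$. Outside $B_4$ we have $|w_\varepsilon-w|\le\varepsilon^2$. Hence (3.1) and (6.1) give
$$u_\varepsilon-u=\mathcal L_\varepsilon E+o(1)\qquad\text{in }L^2(B_4\times(t_1,0)).$$
Multiply by $\partial_tE$ and integrate. Since $\mathcal L_\varepsilon$ is symmetric and nonpositive,
$$\int_{t_1}^0\int_{B_4}(u_\varepsilon-u)(w_\varepsilon-w)\,dx\,dt=\tfrac12\big(\mathcal L_\varepsilon E(0),E(0)\big)_{L^2}+o(1)\le o(1).$$
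The integrand is at least $|\varphi(u_\varepsilon)-\varphi(u)|^2-2M\varepsilon^2$. Thus $w_\varepsilon\to w$ in $L^2(B_4\times(t_1,0))$.

Lemma 6.1 now gives Proposition 3.2(a). For the last assertion, apply the inequality $\|f\|_\infty^2\le C\|f\|_{L^2}\|f\|_{H^1}$ on $(-1,0)$ to $f=(w_\varepsilon-w)(x,\cdot)$, and integrate in $x$. ∎

### 6.2. An order-preserving representation

Let $Y$ be the jump process with the bounded generator $\mathcal L_\varepsilon$, started at $x$.

**Lemma 6.3.** *Let $0<s\le r\le h/16$, $h\le1$ and $x\in D_s$. There are an event $G\subset\{Y_r\in D_h\}$ with $\mathbb P(G^c)\le Cr/h$, and a random nondecreasing map $S:[-s,0]\to[-h,-r]$, such that*
$$\Big|w_\varepsilon(x,t)-\mathbb E\big[w_\varepsilon(Y_r,S(t))\,\mathbf 1_G\big]\Big|\le C\frac rh\qquad\text{for all }t\in[-s,0].\tag{6.3}$$

*Proof. Step 1: The exit time.* Let $\tau$ be the exit time of $Y$ from $D_h$, and put $G=\{\tau>r\}$. The operator $e^{\theta\mathcal L_\varepsilon}$ is the average of $P_{\varepsilon n}$ over a Poisson variable $n$ with mean $\theta/\varepsilon$. It therefore also satisfies (K1). By Chebyshev's inequality and the strong Markov property,
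$$\mathbb P\Big(\sup_{\theta\le r}|Y_\theta-x|\ge2\delta\Big)\le\frac{2C_1r}{\delta^2}\qquad\text{for }0<\delta\le1.\tag{6.4}$$
Taking $\delta=h^{1/4}/4$ gives $\mathbb P(G^c)\le Cr/\sqrt h\le Cr/h$.

*Step 2: The time change.* Extend $u_\varepsilon$ to $t<t_1$ by its value at $t_1$. Along each path of $Y$, and up to time $\tau$, solve
$$\frac d{d\theta}Z_\theta(t)=-\frac1{\varphi_\varepsilon'\big(u_\varepsilon(Y_\theta,Z_\theta(t))\big)},\qquad Z_0(t)=t .$$
The right-hand side is bounded, Lipschitz in $Z$, and at most $-1$. Hence $t\mapsto Z_\theta(t)$ is increasing and $Z_\theta(t)\le t-\theta$.

Fix $t$ and $\alpha\in[-h,-h/2]$, and consider the process $w_\varepsilon(Y_\theta,Z_\theta\vee\alpha)$. Between jumps of $Y$, its derivative is
$$-\mathbf 1_{Z_\theta>\alpha}\,\partial_tu_\varepsilon(Y_\theta,Z_\theta)=-\mathbf 1_{Z_\theta>\alpha}\,\mathcal L_\varepsilon w_\varepsilon(Y_\theta,Z_\theta)\qquad\text{for a.e. }\theta .$$
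Its jumps have compensator $\mathcal L_\varepsilon w_\varepsilon(Y_\theta,Z_\theta\vee\alpha)\,d\theta$. The two contributions cancel while $Z_\theta>\alpha$. Therefore
$$\mathbb E\,w_\varepsilon(Y_{r\wedge\tau},Z_{r\wedge\tau}\vee\alpha)-w_\varepsilon(x,t)=\mathbb E\int_0^{r\wedge\tau}\mathbf 1_{Z_\theta\le\alpha}\,\partial_tu_\varepsilon(Y_\theta,\alpha)\,d\theta.\tag{6.5}$$

*Step 3: Averaging in $\alpha$.* Now let $\alpha$ be uniformly distributed on $[-h,-h/2]$ and independent of $Y$. For each path and each $\theta$, the set $\{\alpha:Z_\theta\le\alpha\}$ is an interval. Hence
$$\Big|\int_{-h}^{-h/2}\mathbf 1_{Z_\theta\le\alpha}\,\partial_tu_\varepsilon(Y_\theta,\alpha)\,d\alpha\Big|\le2M .$$
The average of the right-hand side of (6.5) is thus at most $4Mr/h$ in absolute value. No positive lower bound on $\varphi_\varepsilon'$ enters this estimate.

Set $S(t)=Z_r(t)\vee\alpha$ on $G$, and $S(t)=-h$ on $G^c$. This map is nondecreasing with values in $[-h,-r]$. The contribution of $G^c$ to the left-hand side of (6.5) is at most $M\,\mathbb P(G^c)$. This proves (6.3). ∎

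*Proof of Proposition 3.2(b) and (c).* Let $v_n^\varepsilon$ be defined from $w_\varepsilon$. Apply (6.3) at the $2n$ times realizing $v_n^\varepsilon(x;[-s,0])$, and add with the appropriate signs. Since $S$ preserves their order,
$$v_n^\varepsilon(x;[-s,0])\le e^{r\mathcal L_\varepsilon}\big[\mathbf 1_{D_h}v_n^\varepsilon(\cdot;[-h,-r])\big](x)+2C\frac rh .$$

Next take $r=s$ and $t=0$ in (6.3). On $G$,
$$|w_\varepsilon(Y_s,S(0))-w_\varepsilon(Y_s,0)|\le v_1^\varepsilon(Y_s;[-h,0]).$$
Replacing $\mathbf 1_G$ by $\mathbf 1_{D_h}(Y_s)$ costs at most $M\,\mathbb P(G^c)$. This gives (c) with $w_\varepsilon$ and $e^{s\mathcal L_\varepsilon}$ in place of $w$ and $P_s$.

By Lemma 6.2, $v_n^\varepsilon\to v_n$ and $w_\varepsilon(\cdot,0)\to w(\cdot,0)$ in $L^2(B_2)$. By the spectral theorem, the contractions $e^{r\mathcal L_\varepsilon}$ converge strongly to $P_r$ in $L^2$. Letting $\varepsilon\to0$ completes the proof. ∎

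## Appendix A. Technical results

*Proof of Lemma 3.1.* Integrate the equation in time. For $t_1<t$ in a set of full measure,
$$\mathcal L[W(t)]=F(t):=u(t)-u(t_1)\qquad\text{in }\mathcal D'(B_5),$$
where $\mathcal L=\operatorname{div}(\mathsf aD\,\cdot)$ in the setting of Theorem 2.6. Fix such a $t_1\in(-2,-\frac32)$. It suffices to prove that $\mathcal L_\varepsilon W(t)\to F(t)$ in $L^2(B_4)$, with a bound independent of $t$. We omit $t$ from the notation.

*Lévy operators.* Let $X$ be the process started at $0$, and let $\tau$ be its exit time from $B_{1/2}$. Apply Dynkin's formula to mollifications of $W$ and pass to the limit in $L^2(B_4)$. This gives
$$\mathcal L_\varepsilon W=\frac1\varepsilon\,\mathbb E\int_0^{\varepsilon\wedge\tau}F(\cdot+X_r)\,dr+\frac1\varepsilon\,\mathbb E\big[\big(W(\cdot+X_\varepsilon)-W(\cdot+X_\tau)\big)\mathbf 1_{\tau\le\varepsilon}\big].$$
As in (6.4), $\mathbb P(\tau\le\varepsilon)\le C\varepsilon$. Both terms are therefore uniformly bounded. The first tends to $F$, by continuity of translations in $L^2_{\rm loc}$.

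For $R>1$ we have $\mathbb P(\tau\le\varepsilon,\ |X_\tau|>R)\le\varepsilon\,\mu(\{|z|>R-1\})$. By the strong Markov property, the $L^2(B_4)$ norm of the second term is at most
$$C\sup_{r\le\varepsilon}\mathbb E\|W(\cdot+X_r)-W\|_{L^2(B_{R+4})}+C\mu(\{|z|>R-1\}).$$
Let $\varepsilon\to0$ and then $R\to\infty$.

*Divergence form operators.* Here $W$ is bounded in $H^1(B_5)$, uniformly in $t$. Take $\zeta\in C_c^\infty(B_5)$ with $\zeta=1$ on $B_{9/2}$. The Gaussian upper bound shows that $\mathcal L_\varepsilon((1-\zeta)W)\to0$ uniformly on $B_4$. Moreover,
$$\mathcal L[\zeta W]=\zeta F+\mathsf aDW\cdot D\zeta+\operatorname{div}(W\mathsf aD\zeta),\qquad\mathcal L_\varepsilon(\zeta W)=\frac1\varepsilon\int_0^\varepsilon P_r\mathcal L[\zeta W]\,dr .$$
The contribution of $\zeta F$ converges to $F$ in $L^2(B_4)$.

The other two terms are supported in $K=\operatorname{supp}D\zeta$, which is at distance at least $1/2$ from $B_4$. For $\chi\in L^2$ supported in $B_4$, the Gaffney estimates [3] state that
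$$\|P_r\chi\|_{L^2(K)}+\sqrt r\,\|DP_r\chi\|_{L^2(K)}\le Ce^{-c/r}\|\chi\|_{L^2}.$$
By duality, the contributions of these terms tend to zero in $L^2(B_4)$, uniformly in $t$. ∎

## References

[1] D. G. Aronson, Bounds for the fundamental solution of a parabolic equation, *Bull. Amer. Math. Soc.* 73 (1967).

[2] I. Athanasopoulos and L. A. Caffarelli, Continuity of the temperature in boundary heat control problems, *Adv. Math.* 224 (2010).

[3] P. Auscher, On necessary and sufficient conditions for $L^p$-estimates of Riesz transforms associated to elliptic operators on $\mathbb R^n$ and related estimates, *Mem. Amer. Math. Soc.* 186 (2007).

[4] I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, Disorder, entropy and harmonic functions, *Ann. Probab.* 43 (2015).

[5] L. A. Caffarelli and L. C. Evans, Continuity of the temperature in the two-phase Stefan problem, *Arch. Rational Mech. Anal.* 81 (1983).

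[6] A. de Pablo, F. Quirós and A. Rodríguez, Nonlocal filtration equations with rough kernels, *Nonlinear Anal.* 137 (2016).

[7] A. de Pablo, F. Quirós, A. Rodríguez and J. L. Vázquez, A general fractional porous medium equation, *Comm. Pure Appl. Math.* 65 (2012).

[8] F. del Teso, J. Endal and E. R. Jakobsen, Uniqueness and properties of distributional solutions of nonlocal equations of porous medium type, *Adv. Math.* 305 (2017).

[9] F. del Teso, J. Endal and E. R. Jakobsen, On distributional solutions of local and nonlocal problems of porous medium type, *C. R. Math. Acad. Sci. Paris* 355 (2017).

[10] E. DiBenedetto, Continuity of weak solutions to certain singular parabolic equations, *Ann. Mat. Pura Appl.* 130 (1982).

[11] E. DiBenedetto and V. Vespri, On the singular equation $\beta(u)_t=\Delta u$, *Arch. Rational Mech. Anal.* 132 (1995).

[12] U. Gianazza and N. Liao, Continuity of the temperature in a multi-phase transition problem, *Math. Ann.* 384 (2022).

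[13] K. Kim, H.-S. Lee and H. Prasad, Logarithmic continuity for the nonlocal degenerate two-phase Stefan problem, preprint (2025).

[14] Z. Li, Continuity of solutions to nonlocal nonlinear diffusion equations, arXiv:2611.11235 (2026).

[15] J. Nash, Continuity of solutions of parabolic and elliptic equations, *Amer. J. Math.* 80 (1958).

[16] J. Obłój, The Skorokhod embedding problem and its offspring, *Probab. Surv.* 1 (2004).

[17] O. A. Oleinik, A. S. Kalashnikov and Y.-L. Chzhou, The Cauchy problem and boundary problems for equations of the type of non-stationary filtration, *Izv. Akad. Nauk SSSR Ser. Mat.* 22 (1958).

[18] P. E. Sacks, Continuity of solutions of a singular parabolic equation, *Nonlinear Anal.* 7 (1983).

[19] W. P. Ziemer, Interior and boundary continuity of weak solutions of degenerate parabolic equations, *Trans. Amer. Math. Soc.* 271 (1982).
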